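\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{A nonamenable group of type $\mathbf{F}$ without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finite aspherical $2$-complex whose fundamental group is nonamenable and has no nonabelian free subgroups. This answers a question of Gromov recorded by Lodha, who found the first such group of type $\mathbf F_\infty$. The dimension is the least possible. The proof combines an aspherical embedding construction built from solvable Baumslag--Solitar groups, small cancellation theory, and the recursion theorem.
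\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A group with a nonabelian free subgroup is nonamenable, and the von Neumann--Day problem concerns the converse. The first counterexamples are due to Ol'shanskii \cite{Ol} and Adyan \cite{Ad}. Ol'shanskii and Sapir \cite{OS} found finitely presented ones, and Ivanov \cite{Iv} gave another construction. Monod \cite{Mon} later found counterexamples among groups of piecewise projective homeomorphisms, and Lodha and Moore \cite{LM} isolated a finitely presented one.

A group is of \emph{type $\mathbf F_\infty$} if it has a classifying space with finite skeleta, and of \emph{type $\mathbf F$} if it has a finite classifying space. Lodha \cite{Lod} proved that the Lodha--Moore group is of type $\mathbf F_\infty$, and Farley \cite{Far} extended this to several related groups. In 2026 OpenAI proved that Thompson's group $F$ is nonamenable \cite{OAI} (see also \cite{KL}). By \cite{BS,BG}, it is therefore another counterexample of type $\mathbf F_\infty$.

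All these finitely presented examples contain torsion or free abelian subgroups of infinite rank, so their cohomological dimension is infinite. Ol'shanskii's torsion free monsters have dimension two, but are not finitely presented. Lodha's article ends with the following question, which he attributes to Gromov.

\begin{question}
Can a nonamenable group without nonabelian free subgroups be of type $\mathbf F$?
\end{question}

We show that it can, already in dimension two.

\begin{thm}\label{main}
There is a finite connected $2$-complex $X$ with the following properties.
\begin{enumerate}
\item $X$ is aspherical.
\item $\Gamma=\pi_1X$ has no nonabelian free subgroups.
\item $\Gamma$ is infinite and $\chi(X)>0$.
\end{enumerate}
Consequently $\Gamma$ is a nonamenable group of type $\mathbf F$.
\end{thm}

Nonamenability follows because an infinite amenable group of type $\mathbf F$ has Euler characteristic zero \cite{CG}. The dimension is optimal, since groups of cohomological dimension one are free. We can make $\chi(X)$ arbitrarily large, so there are infinitely many examples. In particular, the Tits alternative fails for groups with finite aspherical presentations.

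\section{Proof Strategy}

As in \cite{OS}, the group $\Gamma$ is an ascending HNN extension of a group without free subgroups, whose infinitely many relators are produced by a machine. We construct a finite complex $Q$ with fundamental group generated by loops $a,b$. It contains loops $a',b'$ that satisfy all the relators $r_1,r_2,\dots$ printed by a given program. The complex $X$ is obtained by adding a stable letter that conjugates $a,b$ to $a',b'$.

Sapir \cite{Sap} proved a Higman embedding theorem that preserves asphericity. We need more, because the free subgroups of the machine must themselves be destroyed without raising the dimension. Our machine is therefore built from copies of $BS(1,11)$, glued along cyclic subgroups. Each copy supplies a family of relations $s_1^ns_2^{-n}s_3^ns_4^{-n}=1$, resembling those of \cite{DL}, and grids of these relations carry the computation. This occupies Sections 4 and 5.

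Sections 6 and 7 study the group $G(H)$ obtained from the machine by making $a',b'$ generate a given group $H$. We prove a linear isoperimetric inequality that also controls the sizes of exponents, uniformly in $H$. In Section 8 we show that it survives small cancellation quotients, with computable constants. Such quotients destroy free subgroups one at a time, as in \cite{Ol,Osin,Hull}.

In Section 9 the recursion theorem provides a program that prints exactly the relators chosen for its own machine. Section 10 proves asphericity. A surviving free subgroup would be conjugate into $\langle a',b'\rangle$, then into the next smaller copy of $\langle a,b\rangle$, and so on. Section 11 excludes this, because each step halves lengths.

\section{Preliminaries}

The letter $c$ denotes a universal constant. The letter $K$ denotes a constant that can be computed from the finite data at hand, and never depends on the variable group $H$ or $G$. Both may change from line to line. We write $\FF$ for the free group on $a,b$.

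\subsection{Weights and fillings}
A \emph{weighted alphabet} is a symmetric set $\cA$ of letters with positive integer weights, such that the letters of weight at most $n$ form a finite set computable from $n$. For a word $w$, let $|w|$ be its length and $\|w\|$ its total weight. For $T\in\{1,2,\dots,\infty\}$, let $\|w\|_T$ be the total weight after replacing each weight by its minimum with $T$.

If $\cA$ generates $G$, then $\Omega(G)$ is the Cayley graph with all edges of length one. A word is \emph{null} if it is trivial in $G$. A \emph{filling} of a null word is a van Kampen diagram whose faces have null labels. Its weight is the sum of the weights of its edges. We allow empty edges of weight zero (the $0$-refinement of \cite{OlBook}), so fillings may be taken to be discs.

\begin{defn}
The group $G$ is \emph{$C$-controlled} if it is torsion free and, for every $T$, each null word $w$ has a filling $\Delta$ with $\|\Delta\|_T\le C\|w\|_T$ whose faces have length at most $C$ or are peripheral. A face is \emph{peripheral} if each cyclic subword of its label is equal in $G$ to $1$ or to a letter of no greater weight.
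\end{defn}

These faces have diameter at most $C$ in $\Omega(G)$. The case $T=1$ is thus a linear isoperimetric inequality, and $\Omega(G)$ is $\delta$-hyperbolic with $\delta$ computable from $C$ \cite[III.H.2.9]{BH}.

The next fact is standard; compare \cite{GW}.

\begin{lem}\label{steiner}
Let $V$ be a set of vertices in a finite connected graph with nonnegative edge weights of sum $W$. If every edge cut separating $V$ has at least $k$ edges, then $V$ lies in a tree of weight at most $2W/k$.
\end{lem}
\begin{proof}
Regard weights as lengths, and let $n(t)$ be the number of components of the $t$-neighbourhood of $V$. Joining components as they merge connects $V$ at cost at most $2\int(n(t)-1)\,dt$. While $n(t)\ge2$, the length of the neighbourhood grows at rate at least $kn(t)$.
\end{proof}

\subsection{Confined pairs}
A pair of isometries $g,h$ is \emph{$(R,N)$-confined} if some point is moved at most $R$ by all words of length at most $N$ in $g,h$. In a graph we take the point to be a vertex.

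\begin{lem}\label{confined}
Let $g,h$ be isometries of a $\delta$-hyperbolic length space, where $\delta\ge1$, and let $R_0=c\delta$.
\begin{enumerate}
\item If $\langle g,h\rangle$ has no loxodromic element, the pair is $(R_0,N)$-confined for every $N$.
\item Given $\delta,R,N$, there is $N'$ such that $(R,N')$-confined implies $(R_0,N)$-confined.
\end{enumerate}
\end{lem}
\begin{proof}
A group with bounded orbits has an orbit of diameter at most a universal multiple of $\delta$. An unbounded group without loxodromics fixes a boundary point, and each finite subset moves points far enough along a quasi-ray to that point by such an amount. This proves (1). For (2), apply the statement about bounded orbits to an ultralimit of counterexamples.
\end{proof}

\subsection{Small cancellation}
We use the geometric theory of \cite{DG,DGO,Cou} in the following form.

\begin{thm}\label{sc}
From $\delta,\lambda$ one can compute $K$ with the following property. Suppose $\Omega(G)$ is $\delta$-hyperbolic, and the paths $\ell_i$ through $1$ labelled $\cdots r_ir_ir_i\cdots$ are $(\lambda,\lambda)$-quasigeodesics for $1\le i\le s$. Suppose the projection of $g\ell_j$ to $\ell_i$ has diameter at most $P\ge1$ unless $i=j$ and $g\in\langle r_i\rangle$, and that $|r_i|\ge KP$. Put $\mathcal N=\nc{r_1,\dots,r_s}$ and $\bar G=G/\mathcal N$.
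\begin{enumerate}
\item Attaching $2$-cells along the $r_i$ to a $K(G,1)$ gives a $K(\bar G,1)$.
\item For $1\ne g\in\mathcal N$, some conjugate $r$ of some $r_i^{\pm1}$ satisfies $d(1,rg)\le d(1,g)-|r_i|/K$.
\item If $G$ is torsion free, so is $\bar G$.
\item There is $R_1$ such that, for all $R,N$ and sufficiently large $N'$, every $(R,N')$-confined pair in $\bar G$ is the image of an $(R_1,N)$-confined pair in $G$.
\end{enumerate}
\end{thm}
\begin{proof}
Rescale $\Omega(G)$ by a factor of order $1/P$, and attach hyperbolic cones of large universal radius along the translates of the $\ell_i$. The resulting space is hyperbolic with a universal constant, and the conjugates of the $\langle r_i\rangle$ form a very rotating family \cite[\S5.3, Proposition 6.23]{DGO}.

By \cite[Theorem 5.3]{DGO}, $\mathcal N$ is a free product of rotation groups, and each of its elliptic elements lies in a rotation group. Every $\mathcal N$-orbit of apices occurs among the factors. Otherwise the remaining orbits would form a very rotating family that generates $\mathcal N$ and violates the statement about elliptic elements. Thus, in the cover with group $\mathcal N$, the lifts of the new cells are attached along a free basis. This gives (1).

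By the Greendlinger lemma \cite[Lemma 5.16]{DGO}, a geodesic from $1$ to $g$ in the coned space crosses an apex with a shortening pair. So a nontrivial rotation takes its exit point from that cone to within $KP$ of its entry point, measured in $\Omega(G)$. These two points are within $KP$ of the projections of $g$ and $1$ to the coned line. Indeed, geodesics of $\Omega(G)$ stay uniformly close to those of the coned space \cite{KR}, and the projection is coarsely Lipschitz outside that cone. Translating by one period gives (2).

The quotient of the coned space by $\mathcal N$ is hyperbolic with a universal constant, and its apices have trivial stabilizers. Away from the apices, the quotient map is isometric on balls that are large compared with this constant \cite[\S3]{Cou}. Apply Lemma \ref{confined}(2) in the quotient. If the resulting point is near an apex, the pair fixes the apex and is trivial. Otherwise the words of length at most $N$ lift, compatibly with multiplication, to elements that move a point a bounded distance. Radial projection to $\Omega(G)$ gives (4). Lifting a finite cyclic group in the same way gives (3).
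\end{proof}

\section{Affine presentations}

An \emph{affine presentation} has a finite set of \emph{types} $q$, and generators $q(n)$ for $n\in\Z$. Its relators consist of finitely many \emph{families}
\[
q_1(\alpha_1n+\beta_1)^{\pm1}\cdots q_k(\alpha_kn+\beta_k)^{\pm1}\qquad(n\in\Z),
\]
with integers $\alpha_i\ne0$ and $\beta_i$, and finitely many \emph{extra relators}. Forgetting the indices in the families gives a finite $2$-complex with one vertex. We call its vertex link the \emph{link} of the presentation. The weight of $q(n)$ is $\omega(n)=1+\lfloor\log_2(1+|n|)\rfloor$.

Fix a program that prints a finite or infinite list $r_1,r_2,\dots$ of words in $a,b$. Let $Z$ be the complex of the presentation $\langle a,b\mid r_1,r_2,\dots\rangle$.

\begin{prop}\label{affine}
From the program one can compute an affine presentation $\cP$, generators $a',b'$ of $\cP$, a decidable presentation $\cE$ on a subset of its generators, and a constant $K$, such that the following hold.
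\begin{enumerate}
\item The families of $\cP$ have length four, and its link has girth at least five.
\item $\cE$ satisfies $C'(1/100)$. Its relators are not proper powers and have length at most $K$. The weights within a relator differ by at most $K$.
\item The complex of $\cP$ is homotopy equivalent to the wedge of $Z$ and the complex of $\cE$. The equivalence takes $a',b'$ to $a,b$ and preserves the generators of $\cE$.
\item For each $q(n)$ one can compute an expression for it as a product of at most $K$ factors. Each factor is a word in $a',b'$ of length at most $K\omega(n)$, or a letter of $\cE$ of weight at most $K\omega(n)$.
\end{enumerate}
\end{prop}
\begin{proof}
We first arrange (2)--(4). Simulate the program by a deterministic counter machine that starts in a state $q_0$ with all counters zero and never halts \cite{Min}. A step increments a counter, or tests a counter and decrements it if it is nonzero. On leaving a state, the machine prints at most one letter. It is in a distinguished state $q_*$ exactly once after completing each word.

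We encode counters by exponents of primes, as in \cite{Min,Con}. Choose distinct odd primes $p,p'$ and $p_1,\dots,p_k$, one $p_i$ for each counter. If $n$ is odd and $p\mid n$, draw an arrow $(q,n)\to(q',n')$ that performs one step on the exponents of the $p_i$ and also multiplies by $p'/p$. Two quantities are constant along arrows: the sum $f$ of the exponents of $p$ and $p'$, and the part $u$ of $n$ prime to all these primes, including its sign. The components are therefore finite trees of depth at most $f$, which we can compute. Each has one \emph{root}, where $p\nmid n$, and at most one \emph{start} $(q_0,up^f)$.

The types are the states, together with $A,B,S_1,S_2$. Fix long positive words $w_0,w_1,w_2$ in two letters that satisfy $C'(1/100)$ and are not proper powers, and put $w_i(n)=w_i(S_1(n),S_2(n))$. Impose
\begin{align*}
&A(n+1)=A(n),\quad B(n+1)=B(n),\\
&q(n)=x_q(n)\,q'(n') &&\text{for each arrow},\\
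&q_*(n)=1 &&\text{for $n$ prime to $2p$},\\
&q_0(n)=w_0(n) &&\text{for $n$ prime to $2p'p_1\cdots p_k$},\\
&S_i(pn)=w_i(n) &&\text{for $n$ odd and $i=1,2$},
\end{align*}
and the extra relators $S_1(1),S_2(1)$. Here $x_q(n)$ is $A(n)^{\pm1}$, $B(n)^{\pm1}$ or empty, according to the letter printed. Splitting into residue classes makes this an affine presentation. Put $a'=A(0)$ and $b'=B(0)$.

Cancel the other $A(n)$ and $B(n)$, and all the $S_i(p^f)$, against their defining relators. The $S_i(p^f)$ become trivial. In each tree, the arrows cancel all generators but one. The last one is cancelled too if the tree has a start or its root has state $q_*$. If both happen, one relator remains. In that case the machine has just completed some $r_j$ at time $f$, and the relator is
\[
r_1\cdots r_j=w_0(up^f).
\]
For $u=1$ we get each of $r_1,r_1r_2,\dots$ exactly once. Sliding these cells over one another turns them into the cells of $Z$. For $u\ne1$, sliding over the cells of $Z$ leaves the relator $w_0(up^f)$.

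Let $\cE$ consist of the surviving generators other than $a',b'$, these relators $w_0(up^f)$, and the surviving relators $S_i(pn)^{-1}w_i(n)$. Then (2) and (3) hold. So does (4), because paths in the tree of $(q,n)$ have length at most $2f\le2\omega(n)$, and all weights in that tree are at most $K\omega(n)$.

To obtain (1), add types $z_0,\dots,z_{M-1}$, for a large multiple $M$ of $100$, and write $\zeta_{Mn+i}=z_i(n)$. Add the families $\zeta_j\zeta_{j+1}\zeta_{j+3}\zeta_{j+7}$ and the extra relators $\zeta_0,\dots,\zeta_6$. These cancel all the $\zeta_j$, one at a time. Their link $L$ is bipartite, with edges from the end of $z_i$ to the beginning of $z_{i+d}$ for $d\in\{1,2,4,-7\}$. The differences of these four numbers are distinct, so $L$ has girth at least six. A \emph{fresh} type is a $z_i$ with $100\mid i$ that has not yet been used below.

Pad each original family with fresh types to an even length of at least four. Replace each occurrence $x(n)$ of a letter by $x'(n)$, where $x'$ is a new type defined by $x'(n)=z(n)x(n)z'(n)$ with $z,z'$ fresh. Then cut the polygon into quadrilaterals, using new types as diagonals. These changes preserve (2)--(4).

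The corners of the subdivided polygons form a forest in the link. Every other new edge meets an end of a fresh type, and each such end meets just one new edge. In $L$, the two ends of a fresh type are at distance at least three, and ends of different fresh types are at distance at least five. So the girth is at least five.
\end{proof}

\section{The group $G(H)$}

\subsection{Atoms}
Let $A\cong BS(1,11)$ be the group of maps $x\mapsto 11^kx+\beta$ with $k\in\Z$ and $\beta\in\Z[1/11]$. We call $k$ the \emph{height}. Put $(b_1,b_2,b_3,b_4)=(0,1,3,2)$ and $s_i(x)=11x-b_i$, with indices modulo four. The $s_i$ generate $A$. The points $o_i=b_i/10$ lie in distinct orbits and have stabilizers $\langle s_i\rangle$. Since $b_1+b_3=b_2+b_4$, we have
\begin{equation}\label{tile}
s_1^ns_2^{-n}s_3^ns_4^{-n}=1\qquad(n\in\Z).
\end{equation}

Let $L_A$ be the graph whose edges are the $A$-translates of $e_i=\{o_i,o_{i+1}\}$. The \emph{atom} is the groupoid with objects $e_1,\dots,e_4$ in which every morphism set is a copy of $A$. Its $i$th \emph{rim} is the subgroupoid on $e_{i-1},e_i$ with morphism sets $\langle s_i\rangle$. Consider a trivial cyclic word in nonidentity rim morphisms, in which consecutive letters belong to different rims. It traces a closed path without backtracking in $L_A$. Its letters correspond to vertices, and their exponents are the differences between the heights of consecutive edges.

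\begin{lem}\label{atom}
\begin{enumerate}
\item $L_A$ has girth four, and its $4$-cycles correspond exactly to the relations \eqref{tile}.
\item In an embedded $k$-cycle, let $\nu$ be the fourth largest absolute value of an exponent. Then all exponents have absolute value at most $k(\nu+k)$.
\end{enumerate}
\end{lem}
\begin{proof}
The graph is simple and bipartite. An edge of height $h$ has displacement $11^h/10$ times a coefficient, which is $1,2,-1,-2$ for the steps $1\to2\to3\to4\to1$. In a $4$-cycle the coefficients at each height sum to zero, because their absolute values sum to less than $11$. So either all heights agree, or they alternate and opposite edges have opposite coefficients. In both cases the cycle visits the four orbits in order. This proves (1).

Suppose the set of heights in a $k$-cycle has a gap longer than $\nu+k$. At most three letters jump over the gap, hence exactly two. The edges above the gap thus form an arc. If their least height is $h$, its displacement lies in $11^h\Z/10$. The complementary arc has displacement smaller than $11^h/10$ in absolute value. Both displacements therefore vanish, and the cycle is not embedded. This proves (2).
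\end{proof}

\subsection{The machine group}
Fix an integer $m$, large compared with the universal constants of Sections 6 and 7. Those constants do not depend on $m$.

Let $Y$ be the complex of $\cP$ without its extra relators, and let $\Sigma$ be the finite square complex obtained by forgetting indices. Subdivide each square of both complexes into $m\times m$ \emph{tiles}. The original vertex is the \emph{base}. The original edges $q(n)$ of $Y$, now paths of length $m$, are \emph{strands}. Over each edge $\varepsilon$ of $\Sigma$ lie edges $\varepsilon(n)$ of $Y$, indexed by the strand or, for an interior edge, by the relator that contains them.

To each edge $\varepsilon$ of $\Sigma$ assign a \emph{line}. This is the groupoid on its two endpoints in which every morphism set is $\Z$. We identify $\varepsilon(n)$ with the morphism $n$ from the initial to the terminal endpoint. To each tile of $\Sigma$ assign an atom. Embed its rims in the lines of the four sides so that \eqref{tile} becomes the boundary of the $n$th tile above it in $Y$. This is possible because the indices of the four sides are injective affine functions of $n$.

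Let $G_\Sigma$ be generated by two free letters $a,b$ and all these morphisms, subject to composition in each groupoid and the identifications along rims. Edge paths in $Y$ are words in $G_\Sigma$, and we obtain a homomorphism $\pi_1Y\to G_\Sigma$.

\begin{lem}\label{cat}
The atoms and lines have vertex groups that embed in $G_\Sigma$. The group $G_\Sigma$ has a finite aspherical $2$-complex $Q_\Sigma$. It acts cocompactly and without inversions on a $\mathrm{CAT}(0)$ triangle complex whose vertex stabilizers are trivial or conjugate to these vertex groups.
\end{lem}
\begin{proof}
Take the barycentric subdivision of $\Sigma$, identify all vertices of $\Sigma$, and add loops $a,b$. Then $G_\Sigma$ is the fundamental group of a complex of groups over this space. It has $A$ at centres of tiles, $\Z$ at midpoints of edges, the rim groups on the segments between these, and trivial groups elsewhere. Use the Euclidean metric of the tiles.

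The local link at a centre is $L_A$, with edges of length $\pi/2$. At a midpoint it is a simple bipartite graph with edges of length $\pi/2$. At the identified vertex it consists of isolated points and the links of $\Sigma$, which have girth at least four. So the complex of groups is nonpositively curved, and \cite[III.$\mathcal C$.4.17]{BH} applies. Replacing the local groups by their standard classifying spaces gives $Q_\Sigma$.
\end{proof}

Let $E$ be the group presented by $\cE$. For a quotient $H$ of $\pi_1Z$, put $D=H*E$. Proposition \ref{affine} gives a surjection $\pi_1Y\to D$.

\begin{defn}
The group $G(H)$ is the pushout of $G_\Sigma\leftarrow\pi_1Y\to D$. The space $W(H)$ is the homotopy pushout of $Q_\Sigma\leftarrow Y\to K(D,1)$. We call $H$ \emph{admissible} if it is a torsion free quotient of $\pi_1Z$.
\end{defn}

\section{Diagrams over $G(H)$}

\subsection{Minimal diagrams}
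Let $\widetilde Y$ be the cover of $Y$ with deck group $D$. A \emph{long letter} is a $D$-orbit of ordered pairs of vertices of $\widetilde Y$. It represents an element of $G(H)$. It is \emph{based} if both vertices lie over the base, so the based long letters are the elements of $D$. Join each vertex of $Y$ to the base by a \emph{connector}, consisting of at most two straight segments within one square or strand.

\begin{lem}\label{straighten}
A path of length $p$ in $Y$ that is closed, or has both ends at the base, is homotopic to a product of at most $cp/m$ strands (freely, in the closed case). An arbitrary path is homotopic to at most $c(p/m+1)$ strands between two connectors.
\end{lem}
\begin{proof}
In the universal cover, an arc shorter than $m/2$ lies in the open star of a vertex of the unsubdivided complex. This settles the first claim for $p<m/2$. Otherwise cut the path into at most $6p/m$ such arcs. Consecutive stars meet, so their centres are at most two strands apart. For the second claim, add connectors first.
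\end{proof}

In this section a \emph{diagram} is a connected labelled graph in the sphere. It may have an \emph{outer face}. Every other face is one of the following.
\begin{itemize}
\item A \emph{line face} or \emph{atom face}, labelled by a closed word in one line or one atom.
\item A \emph{$D$-face}, labelled by a cyclic product of strands and of long letters between their connectors.
\end{itemize}
Each long letter must separate a $D$-face from the outer face. A face is \emph{false} if its label is nontrivial in its groupoid, or in $D$. An atom face labelled by \eqref{tile} is again called a tile. We consider three problems.
\begin{enumerate}
\item[(a)] Find a diagram with no outer face and exactly one false face.
\item[(b)] Find a diagram with no outer face and no false face that represents a nonzero element of $\pi_2W(H)$. Here $D$-faces map to $K(D,1)$, and other faces map to $Q_\Sigma$.
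\item[(c)] Given a null word $w$ in $a,b$, morphisms and long letters, find a diagram with outer face $w$ and no false face.
\end{enumerate}
By van Kampen's lemma, (c) has a solution. For the same reason, if (a) has no solution then $D$ and the vertex groups of the atoms and lines embed in $G(H)$. All arguments below are applied to (a) first. They show that it has no solution, and we may assume this when treating (b) and (c).

We use the following \emph{surgery}. Let $U$ be a connected open union of faces belonging to one groupoid, together with some edges between them. For this purpose tiles may also count as belonging to $D$. Each boundary walk of $U$ bounds a complementary disc. Cap each disc with a single face, which produces several diagrams. In the case of $D$, first put the walk in the required form using Lemma \ref{straighten} and a collar of tiles.

One of the new diagrams solves the same problem. In (a), if a disc without a false face has a nontrivial boundary label, use that disc. Otherwise the false face lies in a complementary disc, whose boundary label is then trivial, and we use that disc. In (b) and (c), all caps have trivial labels. In (b) the original class is the sum of the new ones, because $Q_\Sigma$ and $K(D,1)$ are aspherical. In (c) we keep the disc with the outer face.

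Call a solution \emph{minimal} if it minimizes, lexicographically, the number of $D$-faces, the number of strands on them, the number of corners of atom faces, minus the number of atom faces, and the number of edges.

\begin{lem}\label{reduced}
A minimal diagram has the following properties.
\begin{enumerate}
\item No edge is an identity morphism, and no edge has faces of the same line or the same atom on both sides.
\item Line faces that are not false have at least three sides. Consecutive sides of an atom face are not in the same rim.
\item Two atom corners at a vertex belong to different atoms if they are separated only by a corner of a line face with at least three sides.
\item If an atom face is not false and all its sides lie in rims, it traces an embedded cycle in $L_A$.
\item Distinct $D$-faces neither share an edge nor are joined by a chain of tiles meeting along edges.
\end{enumerate}
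\end{lem}
\begin{proof}
For (1), contract the edge or perform surgery along it. Contracting a loop gives two spheres, one of which is a solution. For (2), delete one edge of a bigon, or cut off the two sides as a triangular line face. An atom face with a single side, lying in a rim, can be regarded as a line face. For (3), cut off the line corner as a triangle and merge it with the two atom faces. This removes an atom corner.

For (4), suppose two sides give the same vertex of $L_A$. Two diagonals then cut the face into a quadrilateral line face and two atom faces, with the same number of atom corners. For (5), surgery would reduce the number of $D$-faces.
\end{proof}

\subsection{The curvature estimate}
Fix a minimal diagram, and give a line morphism with coordinate $n$ the weight $\omega(n)$. In (c), cone off the outer face into \emph{outer triangles}. For $t\ge1$, delete all line morphisms of weight at least $t$, and let $\Theta_t$ be the component of the cone point in the remaining graph. In (a) and (b) we use only $t=1$, and put $\Theta_1=\emptyset$.

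Vertices and edges outside $\Theta_t$ are \emph{deep}. In particular every line morphism of weight at least $t$ is deep. The edges of a strand have equal weights, so all or none of them are deep. A tile is \emph{full} if all its vertices are deep. A face is \emph{irregular} if it is neither a full tile nor a $D$-face. A face is \emph{short} if it is an atom face with one, two or three deep sides, or a line face or outer triangle with exactly one. Define:
\begin{itemize}
\item $P_t$, the number of deep sides of irregular faces;
\item $B_t$, the number of corners of full tiles at vertices over the base;
\item $\sigma_t$, the number of deep strands on $D$-faces;
\item $\eta_t$, the number of short faces, increased by one in (a);
\item $\mu$, the number of unbased long letters.
\end{itemize}

\begin{prop}\label{curvature}
Suppose $t=1$ or $\mu=0$. Then
\[
P_t+B_t\le c(\eta_t+\mu),\qquad \sigma_t\le c(\eta_t/m+\mu).
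\]
If $\mu=0$, there are at most $cm^2\eta_t$ deep edges.
\end{prop}
\begin{proof}
Give atom corners the angle $\pi/2$, line corners the angle $0$, and corners of $D$-faces the angle $\pi$. Let $j(F)$ be the number of deep sides of a face $F$. Put
\begin{align*}
\kappa(v)&=2\pi-\textstyle\sum(\text{angles at }v),\\
\kappa(F)&=2\pi-\pi j(F)+\textstyle\sum(\text{angles of $F$ at deep vertices}).
\end{align*}
Each complementary region of $\Theta_t$ is a disc or the sphere. By Euler's formula, the sum of $\kappa$ over deep vertices and faces with $j(F)>0$ is nonnegative.

Consider a deep vertex with $k$ atom corners. If it has no $D$-corner, Lemma \ref{reduced} gives a nonempty closed path of length $k$, without backtracking, in a link of $\Sigma$. So $k\ge4$ and $\kappa(v)\le0$. Over the base, $k\ge5$ and $\kappa(v)\le-k\pi/10$. If it has at least two $D$-corners, then $\kappa(v)\le-k\pi/2$. If it has one, then $\kappa(v)=\pi-k\pi/2$. This is nonpositive when the $D$-face passes straight through a vertex not over the base, since then $k\ge2$. There are at most $c(\sigma_t+\mu)$ other deep $D$-corners.

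Next consider a face that is not short, and write $j=j(F)$. Full tiles have $\kappa=0$. An irregular atom face with all vertices deep has $j\ge5$, by Lemma \ref{atom}. Any other atom face has at most $j-1$ deep corners, so $\kappa\le(3-j)\pi/2$. In both cases $\kappa\le-j\pi/10$. A line face with $j\ge3$ has $\kappa\le-j\pi/3$. For a $D$-face, $\kappa$ is at most $2\pi$, minus $\pi/2$ for each deep side with an endpoint in $\Theta_t$. At most $\sigma_t+\mu$ of the $D$-faces have deep sides.

A line face with $j=2$ has $\kappa=0$, and both its deep sides have an endpoint in $\Theta_t$. Across each lies an irregular atom face, an outer triangle or a $D$-face, so we can charge the side to that face. Finally, each short face contributes a bounded amount. So do a false face with at most four sides and its vertices, which are the only exceptions to the above in (a). Summing gives
\begin{equation}\label{one}
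P_t+B_t\le c(\sigma_t+\eta_t+\mu).
\end{equation}

Now take a $D$-face. Let $U$ consist of this face and all full tiles reachable from it through full tiles, together with all deep edges between these faces. By Lemma \ref{reduced}(5), the regions $U$ of different $D$-faces are disjoint and share no edges. The boundary of $U$ consists of long letters, strands that are not deep, and some number $p$ of deep sides of irregular faces. Perform surgery on $U$, keeping the strands that are not deep and straightening the other arcs. By minimality and Lemma \ref{straighten}, the face has at most $cp/m$ deep strands, plus $c$ for each of its unbased long letters. Hence
\begin{equation}\label{two}
\sigma_t\le c(P_t/m+\mu).
\end{equation}
As $m$ is large, \eqref{one} and \eqref{two} give the two inequalities.

From a full tile, walk across edges along a fixed route towards a corner of its $m\times m$ square in $\Sigma$. We meet an irregular face or a $D$-face, or reach a corner counted by $B_t$. Each such endpoint arises from at most $m^2$ tiles. If $\mu=0$, there are thus at most $m^2(P_t+B_t+m\sigma_t)$ full tiles, and the last claim follows.
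\end{proof}

\begin{cor}\label{embed}
The group $D$ and the vertex groups of the atoms and lines embed in $G(H)$. Moreover $\pi_2W(H)=0$.
\end{cor}
\begin{proof}
In a minimal solution of (a) or (b) we have $\sigma_1\le c/m<1$, so there are no $D$-faces. This contradicts Lemma \ref{cat}. The first claim follows.

Make a map $S^2\to W(H)$ transverse to $Y$. By the first claim, the circles mapping to $Y$ are trivial in $D$. Capping them in $K(D,1)$ expresses the map as a sum of spheres in which all regions mapping to $K(D,1)$ are discs. Straighten their boundaries into strands. As $Q_\Sigma$ is aspherical, each such sphere is represented by a diagram. It is null-homotopic because (b) has no solution.
\end{proof}

In (c), a face that is short for $t=1$ has a side on $w$. Thus
\begin{equation}\label{eta}
\eta_1\le2|w|.
\end{equation}

\section{The geometry of $G(H)$}

Let $\cA$ be the following alphabet, which does not depend on $H$.
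\begin{itemize}
\item The letters $a^{\pm1},b^{\pm1}$, of weight one.
\item The nonidentity line morphisms, with the weights above.
\item The nonidentity atom morphisms. The weight of each is the least weight of a word in its rims that represents it.
\item An \emph{$H$-letter} $[u]$ of weight $|u|$ for each $1\ne u\in\FF$. It represents $u(a',b')$.
\end{itemize}
Below we multiply all weights except those of $a^{\pm1},b^{\pm1}$ by a constant $\Lambda$.

The \emph{structural relators} are the freely trivial words, the trivial closed words of each atom and line, the relators of $\cE$, and the equations of Proposition \ref{affine}(4). In the last two cases, generators are written as strands and words in $a',b'$ as $H$-letters. This is a decidable set. An \emph{$H$-relator} is a word $[u_1]\cdots[u_k]$ with $u_1\cdots u_k=1$ in $H$. Its \emph{size} is $\sum|u_i|$.

\begin{defn}
Let $G$ be the quotient of $G(H)$ by a finite set $\mathcal R$ of words. It is \emph{$(C,\kappa)$-good} if the following hold.
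\begin{enumerate}
\item[(G1)] $G$ is $C$-controlled.
\item[(G2)] Each null word $w$ has a filling of weight at most $C\|w\|$ whose faces are structural relators, words of $\mathcal R$, or $H$-relators of size at most $\kappa\|w\|$.
\item[(G3)] If $w=[u]$ in $G$, then the word length of $u$ in $H$ is at most $\kappa\|w\|$.
\item[(G4)] For each $R$ there is $N$ such that every $(R,N)$-confined pair in $\Omega(G)$ is conjugate into the image of $H$, or of a vertex group of an atom or line.
\end{enumerate}
\end{defn}

\begin{prop}\label{good}
One can compute $\Lambda$ and $C$ such that $G(H)$ is $(C,1/4)$-good for every admissible $H$.
\end{prop}

We prove this in the next two subsections.

\subsection{Weighted fillings}
First take $\Lambda=1$. Since $\langle a,b\rangle$ is a free factor, it suffices to treat null words $w$ without $a,b$. Fix $T$. Replace each atom letter of weight less than $T$ by a rim word of the same weight, using one atom face. Take a minimal diagram, regarding $H$-letters as based long letters.

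We bound $\sum_{t\le T}\eta_t$. Outer triangles and faces that contain one of the remaining atom letters contribute at most $2\|w\|_T$. Suppose another face, with $k$ sides, is short at level $t$. It has both deep sides and sides in $\Theta_t$, so some side has weight at least $t$. On the other hand, its fourth heaviest side has weight less than $t$. For a line face, the same is true of the second heaviest side. By Lemmas \ref{atom}(2) and \ref{reduced}(4), or by the triangle inequality in $\Z$, this happens for at most $Kk$ values of $t$.

The sum of these numbers $k$ is at most $K|w|$, by \eqref{eta} and Proposition \ref{curvature}. Hence $\sum_{t\le T}\eta_t\le K\|w\|_T$. Summing the last claim of Proposition \ref{curvature} over $t\le T$, we find that the line morphisms in the diagram have total truncated weight at most $K\|w\|_T$. In this bound, each $H$-letter of $w$ may be counted with weight one.

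Now subdivide the $D$-faces. Attach to each strand its equation from Proposition \ref{affine}(4), which multiplies the truncated weight by at most $K$. What remains is a trivial word in $H*E$. It splits into $H$-relators and trivial words of $\cE$, with each letter used once.

Fill the words of $\cE$ by Dehn's algorithm. After adding $K$ to each truncated weight, the letters of a relator have weights within a factor of two. Each step replaces more than $97\%$ of a relator by its complement \cite[Chapter V]{LS}, and so lowers the weight by a fixed proportion of the weight of that relator. The cost is therefore linear.

We obtain a filling of truncated weight at most $K\|w\|_T$. Atom faces, line faces and $H$-relators are peripheral, and the other faces have length at most $K$. This gives the fillings in (G1). Taking $T=\infty$ gives (G2) with $\kappa=K$. Apply the construction to $w[u]^{-1}$. The other letters in the $H$-relator containing $[u]^{-1}$ have total size at most $K\|w\|$, which gives (G3) with $\kappa=K$. Finally take $\Lambda=4K$ and increase $C$. Then $\kappa=1/4$.

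\subsection{Confined pairs}
It remains to prove (G4). Applied to finite cyclic subgroups, it also shows that $G(H)$ is torsion free, by Corollary \ref{embed}.

Let $\Omega_1$ be the Cayley graph of $G(H)$ without the $H$-letters. There is a $D$-equivariant map from the vertices of $\widetilde Y$ to $G(H)$. Form $\widehat\Omega$ from $\Omega_1$ by adding a \emph{cone vertex} for each coset $gD$, with an edge to the image of $gv$ for each vertex $v$ of $\widetilde Y$. The \emph{angle} between two edges at a cone vertex is the corresponding distance in $\widetilde Y$. Passing through a cone vertex reads a long letter. We record three consequences of Proposition \ref{curvature} and \eqref{eta}, for a closed path of length $l$.

\begin{enumerate}
\item[(i)] \emph{$\widehat\Omega$ is hyperbolic with a universal constant.} Merge adjacent full tiles and $D$-faces in a minimal diagram. At most $cl$ edges remain, and each region lies in the star of a vertex. This is a linear isoperimetric inequality.
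\item[(ii)] \emph{If the path visits a cone vertex only once, its angle there is at most $cl$.} The $D$-face of this long letter has no other long letter. So the boundary of its region $U$ joins the ends of the letter by at most $P_1$ edges of $\widetilde Y$.
\item[(iii)] \emph{If the path lies in $\Omega_1$ and $l<m/c$, its label is trivial in $G_\Sigma$.} In this case $\sigma_1=0$.
\end{enumerate}

Let $R_0$ be the constant of Lemma \ref{confined} for $\widehat\Omega$, and let $\theta$ be the bound in (ii) for $l\le5R_0$. Let $g,h$ be $(R,N)$-confined in $\Omega(G(H))$, with $N$ large. Define
\[
\rho(n)=\min_x\max_{|w|\le n}d(x,wx),
\]
where $x$ runs over the vertices of $\widehat\Omega$ and $w$ over words in $g,h$. By Lemma \ref{confined}(2), $\rho\le R_0$ on an initial interval that grows with $N$. As $\rho$ is a nondecreasing integer function, we can find $n$ with $\rho(n)=\rho(5n)\le R_0$, and $n$ is as large as we wish if $N$ is large. Let $x$ realize $\rho(5n)$.

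We claim that geodesics between vertices $ux,u'x$ with $|u|,|u'|\le n$ have all angles at most $\theta$. Suppose one has a larger angle at $y$. By (ii), for each vertex within $2R_0$ of both ends, $y$ lies on a geodesic from that vertex to one of the ends. For $|w|\le n$, apply this to $wy$, and then apply it to the translated geodesic through $wy$. We get $d(y,wy)\le\rho(5n)-2$, contradicting $\rho(n)=\rho(5n)$.

Suppose first that $g,h$ do not both fix a cone vertex. We show that the pair is $((R_0+6)\theta,n-1)$-confined in $\Omega_1$. If $x\in\Omega_1$, replace each passage through a cone vertex by a path of length at most $\theta$. Otherwise we may assume $gx\ne x$. Let $e$ be the first edge of a geodesic from $x$ to $gx$, and let $z$ be its other end. By (ii) and the claim, $e$ makes an angle at most $3\theta$ with any geodesic from $x$ to $ux\ne x$, for $|u|\le n$. Using this at $x$ and at $wx$ bounds the distance from $z$ to $wz$ as required.

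The number $(R_0+6)\theta$ is universal and $m$ is large. By (iii), the pair lifts to a pair in $G_\Sigma$ with the same confinement. For large $n$, the lifted pair fixes a vertex of the complex in Lemma \ref{cat}. Indeed, an ultralimit of counterexamples has a bounded orbit in a complete $\mathrm{CAT}(0)$ space, hence a fixed point. Some counterexample would then move a point by an arbitrarily small amount. Since the complex has finitely many shapes and the action has no inversions, it would fix a vertex.

Suppose finally that $g,h$ fix a cone vertex, so that after conjugation they lie in $D$. The bound on $\sigma_1$ and Proposition \ref{affine}(4) show that length in $D$, with respect to $H$ and the generators of $\cE$, is at most $K$ times distance in $\Omega(G(H))$. So $g$, $h$ and $gh$ have stable length at most $KR/N$ in $D$.

An element of $H*E$ that is not conjugate into a factor has stable length at least one. A nontrivial element of $E$ has stable length at least $1/K$. To see this, let $v$ be a shortest word in its conjugacy class. By $C'(1/100)$, a power $v^k$ contains at most $51\%$ of a relator. So a reduced diagram between $v^k$ and a geodesic is a ladder \cite{Str}, and its faces have length at most $K$.

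For large $N$, therefore, each of $g,h,gh$ is conjugate into $H$. By Serre's lemma $\langle g,h\rangle$ fixes a vertex of the Bass--Serre tree, and so is conjugate into $H$. This proves Proposition \ref{good}.\qed

\section{Small cancellation quotients}

In this section $G$ is any $C$-controlled group over a given weighted alphabet. A word $y$ is \emph{$\lambda$-straight} if the path $\ell$ through $1$ labelled $\cdots yyy\cdots$ is a $(\lambda,\lambda)$-quasigeodesic in $\Omega(G)$.

\begin{lem}\label{overlap}
Let $y$ be $\lambda$-straight. Its centralizer is infinite cyclic. From $C,\lambda,y,R$ one can compute $K$ such that $g$ commutes with $y$ whenever a segment of $\ell$ of length $K$ lies within $R$ of $g\ell$.
\end{lem}
\begin{proof}
Take a subsegment of length $n$, and join its ends to $g\ell$ by paths of length at most $R$. The resulting quadrilateral has a filling with $\|\Delta\|_T\le K(n+T)$. Faces have bounded diameter, so for large $n$ the level sets of the distance from one end give $n/K$ edge-disjoint paths across it. One of these has truncated weight at most $K(1+T/n)$. For computable $T$ and $n$ this is less than $T$, so the path has actual weight less than $T$.

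Doing this on many disjoint subsegments gives elements $y^{-i}gy^j$ of bounded weight, with distinct values of $i$. Two of them coincide, so $gy^qg^{-1}=y^p$ with $p\ne0$. Comparing stable lengths gives $q=\pm p$.

The elements $g$ that satisfy such an equation form a group. For each of them $g\ell$ is uniformly close to $\ell$, so the argument above shows that this group has finitely many double cosets of $\langle y\rangle$. Each is a finite union of cosets. The group is thus virtually cyclic and torsion free, hence cyclic.
\end{proof}

The next lemma certifies straightness by finitely many inequations. We say that a group \emph{avoids} a set of words if none of them is trivial in it.

\begin{lem}\label{certificate}
From $C$, $y$ and an integer $k\ge1$ one can compute $\lambda$ and a finite set of words $I(y,k)$ such that:
\begin{enumerate}
\item if $G$ avoids $I(y,k)$, then $y$ is $\lambda$-straight;
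\item if $y$ is loxodromic, then $G$ avoids $I(y,k)$ for some $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose a nonempty word $u$ equals a word $v$ of length at most $d$, where $d\ge1$. We claim that $u$ equals a word of length at most $Kd$ and weight at most $Kd\|u\|$, where $K$ depends only on $C$.

Fill $uv^{-1}$ with $T=\|u\|+1$. Mark the edges of $v$ and all edges of weight at least $T$. There are at most $Kd$ marked edges, and the unmarked edges have total weight at most $KdT$. Take the boundary modulo two of the union of the faces with a marked edge. It shows that the ends of $v$ are connected within the unmarked arcs of these faces. There are at most $Kd$ such arcs. Choose a connecting path that uses at most one subarc of each, and replace subarcs of peripheral faces by letters. This proves the claim.

Choose $M$, by the local-to-global property of quasigeodesics, so that the inequalities $d(1,y^i)>\lfloor i/k\rfloor$ for $k\le i\le M$ force $y$ to be $\lambda$-straight. Both $M$ and $\lambda$ are computable. Let $I(y,k)$ consist of all $y^iv^{-1}$ with $k\le i\le M$, $|v|\le Ki/k$ and $\|v\|\le Ki^2\|y\|$. The claim gives (1). For (2), take $K/k$ smaller than the stable length of $y$.
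\end{proof}

Given words $y,x,x_1,\dots,x_s$ and an integer $N$, put $n_{ij}=N(sN+(i-1)N+j)$ and
\begin{equation}\label{relator}
\rho_i=x_iy^{n_{i1}}xy^{n_{i2}}\cdots xy^{n_{iN}}\qquad(1\le i\le s).
\end{equation}

\begin{prop}\label{step}
From these words and $C,\lambda,L$ and a rational $\epsilon>0$ one can compute $N_0$, and for each $N\ge N_0$ a number $C'$, with the following property. Suppose $G$ is $C$-controlled, $y$ is $\lambda$-straight, and none of $x,x_1,\dots,x_s$ commutes with $y$. Put $\bar G=G/\nc{\rho_1,\dots,\rho_s}$.
\begin{enumerate}
\item Theorem \ref{sc} applies to the $\rho_i$. Words of length at most $L$ that are nontrivial in $G$ are nontrivial in $\bar G$.
\item $\bar G$ is $C'$-controlled.
\item Each word $w$ that is null in $\bar G$ has a filling of weight at most $C'\|w\|$ whose faces are labelled $\rho_i^{\pm1}$ or are null in $G$. On each face of the second kind, the sides not on $w$ have total weight at most $\epsilon\|w\|$.
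\end{enumerate}
\end{prop}
\begin{proof}
The constants $K$ in this proof do not depend on $N$.

(1) The axis of $\rho_i$ consists of \emph{blocks} $y^{n_{ij}}$, joined by paths of bounded length. By Lemma \ref{overlap}, consecutive blocks lie on translates of $\ell$ with overlap at most $K$. So for large $N$ the axis is a $(K,K)$-quasigeodesic.

Suppose the axis of $\rho_i$ and the $g$-translate of another axis overlap in length at least $KN^2$. The overlap contains two consecutive blocks of the first axis. By Lemma \ref{overlap}, each agrees, up to an error $K$ at its ends, with a block of the second axis on a parallel translate of $\ell$ with the same orientation. Distinct $n_{ij}$ differ by at least $N$, so matched blocks have the same indices. After multiplication by a power of $\rho_i$, the element $g$ therefore centralizes the conjugates of $y$ belonging to two consecutive blocks. These cyclic centralizers meet trivially, so $g=1$.

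Thus Theorem \ref{sc} applies with $P=KN^2$ and $|\rho_i|\ge N^3$. Nontrivial elements of the kernel have length at least $N^3/K$, which proves (1). Moreover, a word $w$ in the kernel is a product of $k\le K|w|/N^3$ conjugates of the $\rho_i^{\pm1}$. Take $k$ minimal.

(2) Fix $T$. Consider a disc bounded by $w$ that contains $k$ disjoint $\rho$-faces, joined to the boundary by a forest, so that the rest of the disc is a single face with label $w'$ null in $G$. Such discs exist. Choose one whose forest has the least truncated weight $\tau$. Fill $w'$ using the control of $G$. The resulting diagram has truncated weight at most
\begin{equation}\label{frame}
K(\|w\|_T+kN^3+\tau)\le K(\|w\|_T+\tau).
\end{equation}

Contract the outer boundary and each $\rho$-face to a point. A minimal edge cut that separates these points is crossed by a closed curve enclosing some $\rho$-faces. If the cut has $j$ edges, this curve represents an element of the kernel of length at most $Cj$. This element is nontrivial in $G$, by minimality of $k$. Hence $j\ge N^3/K$.

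Lemma \ref{steiner} now gives another such forest, and minimality gives $\tau\le KN^{-3}(\|w\|_T+\tau)$. So $\tau\le KN^{-3}\|w\|_T$ for large $N$. By \eqref{frame} and Theorem \ref{sc}(3), $\bar G$ is controlled.

(3) Take $T=\infty$. We may assume the contracted forest has no leaves other than the $k+1$ contracted points. Then $w'$ consists of the edges of $w$, two copies of the forest, and at most $2k$ arcs of relators. The filling of $w'$ maps to $\Omega(G)$. Define the height of a vertex to be its distance from $1$ there.

Choose $C+1$ consecutive residues modulo $N$, and mark the edges that have an endpoint at one of these heights. By averaging, we can arrange that the marked edges have total weight at most $K\|w\|/N$. Keep only the boundary $w'$ and the marked edges, and discard the components that do not contain $w'$.

Original faces have diameter at most $C$, so the heights along the boundary of each new face lie in an interval of length $2N$. A $(K,K)$-quasigeodesic in a hyperbolic graph has at most $KN$ edges with heights in such an interval. So the sides of a new face that are not on $w$ have total weight at most
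\[
2\tau+KNk+K\|w\|/N\le K\|w\|/N.
\]
For large $N$ this is at most $\epsilon\|w\|$. Gluing back the $\rho$-faces proves (3).
\end{proof}

\begin{cor}\label{staygood}
In Proposition \ref{step}, suppose $G$ is a $(C,\kappa)$-good quotient of $G(H)$ with $\kappa<1/2$. For a computable choice of $\epsilon$, the group $\bar G$ is $(C'',\kappa')$-good, with computable $C''$ and $\kappa'<1/2$.
\end{cor}
\begin{proof}
Properties (G1) and (G4) follow from Proposition \ref{step}(2) and Theorem \ref{sc}(4). The faces in Proposition \ref{step}(3) that are null in $G$ have weight at most $(1+\epsilon)\|w\|$. Refilling them gives (G2) with $(1+\epsilon)\kappa$.

For (G3), take $u$ shortest in $H$ and fill $w[u]^{-1}$. The face containing $[u]^{-1}$ gives $|u|\le\kappa(\|w\|+\epsilon(\|w\|+\Lambda|u|))$. So we may take $\kappa'=\kappa(1+\epsilon)/(1-\epsilon\Lambda\kappa)$.
\end{proof}

\section{The complex $X$}

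\subsection{The complex of a program}
We first reduce to two generators. The letters $\varepsilon(0),\varepsilon(1)$, for edges $\varepsilon$ of $\Sigma$, generate $G_\Sigma$ together with $a,b$. List them as $\xi_1,\dots,\xi_s$, padding the list with empty words as needed below. Apply Corollary \ref{staygood} to $G(H)$ with $y=a$, $x=b$ and $x_i=\xi_ib$. The hypotheses hold because $G(H)$ retracts onto $\FF$.

We get a finite set $\mathcal R_0$ of relators, independent of $H$, such that $G_0(H)=G(H)/\nc{\mathcal R_0}$ is $(C_0,\kappa_0)$-good for all admissible $H$, with $\kappa_0<1/2$. These relators express each letter of $\cA$ as a computable word in $a,b$, and we use these expressions without comment. Let $\psi\colon\FF\to\FF$ send $a,b$ to the words for $a',b'$.

\begin{defn}
The complex $Q$ is obtained from $Q_\Sigma$ by attaching $2$-cells along the extra relators of $\cP$ and along $\mathcal R_0$. The complex $X$ is obtained from $Q$ by adding a loop $t$ and $2$-cells for $tat^{-1}=a'$ and $tbt^{-1}=b'$.
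\end{defn}

Each empty word in the list of the $\xi_i$ adds one $2$-cell. We use enough of them to make $\chi(X)>0$.

We also associate a group $B$ with the program. Define quotients of $\FF$ by
\[
H_0=\FF/\nc{r_1,r_2,\dots},\qquad H_{k+1}=G_0(H_k)/\nc{r_1,r_2,\dots}.
\]
By induction $H_{k+1}$ is a quotient of $H_k$. Let $B$ be the direct limit. Then $B=G_0(B)/\nc{r_1,r_2,\dots}$, and $\psi$ induces an endomorphism of $B$.

\subsection{The choice of program}
We describe a procedure that takes a program as input and prints a list of words. By Kleene's recursion theorem \cite{Rog}, some program prints the same list as the procedure prints on that input. We use this program, and write $r_1,r_2,\dots$ for the common list. Put
\[
\FF_n=\FF/\nc{r_1,\dots,r_n},\qquad G_n(H)=G_0(H)/\nc{r_1,\dots,r_n}.
\]

After printing $n$ words, the procedure holds numbers $C_n$ and $\kappa_n<1/2$, and a finite set $S_n$ of words in $a,b$, with the following properties.
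\begin{enumerate}
\item[(I1)] The presentation of $\FF_n$ is aspherical. This group avoids $S_n$ and is $C_n$-controlled over $\{a,b\}^{\pm1}$. Each null word $w$ has a filling of weight at most $C_n\|w\|$ by the $r_i$ and freely trivial words.
\item[(I2)] If $H$ is admissible and avoids $S_n$, then $G_n(H)$ is $(C_n,\kappa_n)$-good and avoids $S_n$.
\end{enumerate}
They hold for $n=0$, with $S_0=\emptyset$.

For $L\ge1$, let $T_n(L)$ be the least set of words in $a,b$ of length at most $L$ with the following closure property. It contains each such word that has a filling of weight at most $C_nL$ whose faces are structural relators, words of $\mathcal R_0\cup\{r_1,\dots,r_n\}$, or words $[u_1]\cdots[u_k]$ with $u_1\cdots u_k\in T_n(L)$. This finite set is computable, and its elements are trivial in $B$. Let $S_n(L)$ be its complement among the words of length at most $L$.

By (I1), $\FF_n$ avoids $S_n(L)$. By (G2) and $\kappa_n<1$, if an admissible group $H$ avoids $S_n\cup S_n(L)$, then so does $G_n(H)$. Hence \emph{(I1) and (I2) remain true if $S_n$ is enlarged by $S_n(L)$.}

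The procedure treats all pairs $g,h\in\FF$ in turn. For the current pair, it searches through all $L$ and all finite data for one of the following.
\begin{enumerate}
\item[(A)] A nonempty reduced word $v$ in two letters with $v(g,h)\in T_n(L)$.
\item[(B)] Words $z,g',h'$ such that $z^{-1}gz\,\psi(g')^{-1}$ and $z^{-1}hz\,\psi(h')^{-1}$ lie in $T_n(L)$.
\item[(C)] Words $x,y$ in $g,h$, and an integer $k$, such that $[x,y]$ and all words of $I(y,k)$ lie in $S_n(L)$. Here $I(y,k)$ is the union of the sets given by Lemma \ref{certificate} for $C_n$ and the two alphabets $\cA$ and $\{a,b\}^{\pm1}$.
\end{enumerate}

In cases (A) and (B) it passes to the next pair. In case (C) it first puts $S_{n+1}=S_n\cup S_n(L)$ and prints a word $r_{n+1}$ of the form \eqref{relator}, with $s=1$ and $x_1=x$. The hypotheses of Proposition \ref{step} hold in $\FF_n$, and in $G_n(H)$ for every admissible $H$ that avoids $S_{n+1}$. The procedure takes $N$ large enough for Corollary \ref{staygood}, and large enough that the words of $S_{n+1}$ stay nontrivial. Then (I1) and (I2) hold for $n+1$, with computable constants.

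\begin{lem}\label{limit}
The groups $H_k$ and $B$ are admissible and avoid every $S_n$ that is defined. Every search of the procedure terminates.
\end{lem}
\begin{proof}
Being torsion free and avoiding a set of words both pass to direct limits. So the first claim holds for $H_0$ by (I1), then for each $H_k$ by (I2), and then for $B$.

Suppose the search for $g,h$ runs forever after $n$ words have been printed. Then the whole list is $r_1,\dots,r_n$. The argument just given shows that $B$ avoids every $S_n(L)$. Thus $T_n(L)$ consists of exactly the words of length at most $L$ that are trivial in $B$. Also $B=G_n(B)$ is good, by (I2).

If $\langle g,h\rangle$ has no loxodromic element on $\Omega(G_n(B))$, then by Lemma \ref{confined}(1) and (G4) it is solvable or conjugate into $\psi(B)$. The search then finds (A) or (B). Otherwise let $y\in\langle g,h\rangle$ be loxodromic. If $g$ and $h$ both commute with $y$, they commute with each other by Lemma \ref{overlap}, and the search finds (A). If not, it finds (C), by Lemma \ref{certificate}(2). In each case we have a contradiction.
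\end{proof}

\section{$X$ is aspherical}

Let $X_0$ be a wedge of two circles $a,b$. Form $X_{k+1}$ from $X_k$ and a new copy of $Q$, using a cylinder to join the loops $a,b$ of $X_k$ to the loops $a',b'$ of $Q$. The loops $a,b$ of $X_{k+1}$ are those of the new copy. The infinite cyclic cover of $X$ is an increasing union of copies of the $X_k$, so it suffices to show that each $X_k$ is aspherical.

Let $M_k$ be $X_k$ with $2$-cells attached along all the $r_j(a,b)$. We prove by induction that $X_k$ is aspherical and that $M_k$ is a $K(H_k,1)$. For $k=0$ we have $M_0=Z$, which is aspherical by (I1).

Assume the claim for $k$. By Proposition \ref{affine}(3), the homotopy pushout of $M_k$ and the complex of $\cP$ along $Z$ is a wedge of $M_k$ and the complex of $\cE$. The latter is aspherical by Proposition \ref{affine}(2), so this is a $K(H_k*E,1)$.

Let $Q^-$ be $Q$ without the cells of $\mathcal R_0$. It is the homotopy pushout of $Q_\Sigma$ and the complex of $\cP$ along $Y$. Hence, with all unions denoting homotopy pushouts,
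\[
W(H_k)\simeq Q^-\cup_ZM_k\simeq Q^-\cup_{X_0}X_k.
\]
The second equivalence holds because $M_k=Z\cup_{X_0}X_k$. The last space is a $2$-complex, and its $\pi_2$ vanishes by Corollary \ref{embed}. It is therefore a $K(G(H_k),1)$.

Attaching the cells of $\mathcal R_0$ gives $X_{k+1}$. Attaching the cells $r_1,r_2,\dots$ in turn then gives $M_{k+1}$. By Lemma \ref{limit} and the construction, Theorem \ref{sc}(1) applies at each step. So both complexes are aspherical, and the induction is complete.\qed

\section{$\Gamma$ has no free subgroups}

\begin{lem}
The group $B$ has no nonabelian free subgroups.
\end{lem}
\begin{proof}
Write $|\cdot|_B$ for word length in $a,b$. If a word $w$ in $a,b$ equals $\psi(u)$ in $B$, then it does so in some $G_n(H_k)$. Since $\|w\|=|w|$, property (G3) gives
\begin{equation}\label{half}
|u|_B\le\tfrac12|\psi(u)|_B.
\end{equation}

For $g,h\in B$, put
\[
\gamma(g,h)=\limsup_{N\to\infty}\frac1N\max_{|v|\le N}|v(g,h)|_B.
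\]
This is finite and invariant under simultaneous conjugation. If $g,h$ freely generate a free group, then $\gamma(g,h)\ge1$. Indeed, there are at least $3^N$ distinct elements $v(g,h)$ with $|v|\le N$, while a ball of radius $R$ in $B$ has at most $2\cdot3^R$ elements.

Suppose $g,h$ is such a free pair, and consider the outcome of its search. It is not (A). Nor is it (C): there $x,y$ do not commute in $B$, so they form a free pair, yet the nonempty positive word $r_{n+1}$ in $x,y$ is trivial. So the outcome is (B), and $(g,h)$ is conjugate to $(\psi(g'),\psi(h'))$. Then $g',h'$ is again a free pair, and \eqref{half} gives $\gamma(g',h')\le\gamma(g,h)/2$. Repeating this produces a free pair with $\gamma<1$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The complex $X$ is finite and $2$-dimensional, with $\chi(X)>0$, and it is aspherical by Section 10. The exponent sum of $t$ maps $\Gamma$ onto $\Z$.

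Since $\pi_1Q$ is generated by $a,b$, the kernel of this map is the increasing union of the subgroups $t^{-k}\langle a,b\rangle t^k$. In $\Gamma$, the elements $a,b$ satisfy the relations of every $\pi_1X_k$. They also satisfy every $r_j$, because their conjugates $a',b'$ do. So $\langle a,b\rangle$ is a quotient of $B$, and the kernel has no nonabelian free subgroups. The commutator subgroup of any subgroup of $\Gamma$ lies in this kernel, so $\Gamma$ has none either.
\end{proof}

\section{A question}

The group $\Gamma$ maps onto $\Z$, and the construction relies on solvable Baumslag--Solitar subgroups. We do not know how to remove either feature. The strongest form of this problem is the following.

\begin{question}
Is there a noncyclic group of type $\mathbf F$ all of whose proper subgroups are cyclic?
\end{question}

\end{document}
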